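# When do the quenched and averaged rate functions of a random walk in random environment agree? A complete answer in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every i.i.d. uniformly elliptic nearest-neighbour environment on $\mathbb Z^2$ or $\mathbb Z^3$, we determine exactly where the quenched and averaged large deviation rate functions agree. We assume neither ballisticity, nor symmetry, nor small disorder. Unless the transition probabilities satisfy a nontrivial linear relation, the two functions agree only at the origin and on their common zero set. For every non-deterministic environment they differ on an open set of full measure in their domain.

## 1. Introduction

Let $(\omega(z,\cdot))_{z\in\mathbb Z^d}$ be i.i.d. probability vectors on the $2d$ unit vectors $e$, with law $\mathbb P$ and with $\omega(z,e)\ge\kappa>0$. The walk jumps from $z$ to $z+e$ with probability $\omega(z,e)$. Put

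$$\alpha(e)=\mathbb E\,\omega(0,e),\qquad \varphi_\theta=\sum_e\omega(0,e)\,\mathrm e^{\theta\cdot e},\qquad \mathbb D=\{x\in\mathbb R^d:|x|_1\le1\}.$$

Varadhan [V] proved that $X_n/n$ satisfies quenched and averaged large deviation principles. The rate functions $I_q\ge I_a$ are convex, and they are finite and continuous on $\mathbb D$. He also proved that they have the same zero set, which is a point or a segment, and that

$$I_q(0)=I_a(0)=-\log\ \min_\theta\ \operatorname{ess\,sup}\varphi_\theta. \tag{1.1}$$

This left open the problem of deciding where else $I_q=I_a$.

### Previous results

* For $d=1$, Comets, Gantert and Zeitouni [CGZ] solved the problem. In a non-deterministic environment, equality holds on $\mathbb D$ only at $0$ and on the zero set.
* For $d\ge4$, equality can hold on open sets. Yilmaz [Y2] proved this under Sznitman's ballisticity condition (T). Bazaes, Mukherjee, Ramírez and Saglietti proved it at low disorder, in the interior of $\mathbb D$ [BMRS1] and on $\partial\mathbb D$ [BMRS2].
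* For $d=2,3$, the best result in the interior is, to our knowledge, that of Yilmaz and Zeitouni [YZ]. They treat non-nestling walks under a correlation condition. They verify this condition for small, laterally symmetric perturbations of a biased walk in which $\omega(0,\pm e_d)$ are deterministic. For these walks, $I_q$ and $I_a$ are not identically equal on any neighbourhood of the velocity.

More is known for directed models, where no site is revisited [L, YZ, Ba], and for walks in random potentials with a positive killing rate [Z, IV].

### Results

Let
$$\Theta=\{\theta\in\mathbb R^d:\ \varphi_\theta\text{ is a.s. constant}\}.$$
This set contains $0$. For $\theta\in\Theta$, the formula $\omega^\theta(z,e)=\omega(z,e)\mathrm e^{\theta\cdot e}/\varphi_\theta$ defines another i.i.d. uniformly elliptic environment. Let $Z_\theta$ be the common zero set of its two rate functions.

**Theorem 1.** *Let $d\in\{2,3\}$.*

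*(a) For $x\ne0$ in the interior of $\mathbb D$, we have $I_q(x)=I_a(x)$ if and only if $x\in Z_\theta$ for some $\theta\in\Theta$.*

*(b) For $x\in\partial\mathbb D$, write $x_i=s_i|x_i|$ with $s_i=\pm1$. Then $I_q(x)=I_a(x)$ if and only if*
$$\sum_{i=1}^d|x_i|\,\frac{\omega(0,s_ie_i)}{\alpha(s_ie_i)}=1\quad\text{a.s.}$$

**Corollary 2.** *Let $d\in\{2,3\}$.*

*(i) Suppose that the law of $\omega(0,\cdot)$ is not carried by a proper affine subspace of $\{p:\sum_ep(e)=1\}$. Then, for $x\in\mathbb D$,*
$$I_q(x)=I_a(x)\iff x=0\ \text{ or }\ I_a(x)=0.$$

*(ii) If $\omega(0,\cdot)$ is not deterministic, then $\{x\in\mathbb D:I_q(x)=I_a(x)\}$ is closed and Lebesgue-null.*

The substance is part (a). It covers nestling and non-ballistic walks, as well as the affine pieces of the rate functions. Part (b) concerns a directed model and is close to [L, YZ, Ba]; it follows from the same proof and completes the classification.

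Nonzero elements of $\Theta$ do occur. For example, $\mathbb Re_d\subset\Theta$ for the walks of [YZ]. By [Y2, BMRS1], part (a) and the corollary fail for every $d\ge4$.

### Method

For a general walk, no regeneration structure is available at an atypical velocity. We show that the equality $I_q(x)=I_a(x)$ itself produces one, with all moments finite (Proposition 8). This holds in every dimension $d\ge2$.

For $d\le3$ we then show that equality is impossible if the regenerating path changes the mean frequency of some local pattern in the environment (Proposition 10).

Finally we need such a pattern. In place of the single-site correlation of [YZ], we use a large favourable patch. A patch of size $L$ gains a factor exponential in $L$, while all possible cancellations are polynomial in $L$.

We borrow several techniques:

* regeneration and skeleton decompositions [SZ, IV];
* lattice animal bounds [M];
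* size-biasing along a path [Bi];
* coarse graining with a quadratic statistic in the marginal dimension [GLT, L].

**Conventions.** We write $|\cdot|$ for the sup norm. All paths are nearest-neighbour. The positive constants $c,C$ may change from line to line. A function of $n$ is *rapidly decreasing* if it is $O(n^{-k})$ for every $k$. Sections 2–4 hold for all $d\ge2$.

## 2. Weighted bridges

### 2.1. Definitions

Let $(w(z,\cdot))_{z\in\mathbb Z^d}$ be i.i.d. bounded nonnegative weights. For a path $\gamma=(\gamma_0,\dots,\gamma_n)$ set
$$w(\gamma)=\prod_{i<n}w(\gamma_i,\gamma_{i+1}-\gamma_i),\qquad \operatorname{rad}\gamma=\max_i|\gamma_i-\gamma_0|.$$
For a set $\Gamma$ of paths, $w(\Gamma)=\sum_{\gamma\in\Gamma}w(\gamma)$ is its *weight* and $\mathbb Ew(\Gamma)$ is its *averaged weight*.

Fix $\ell\ne0$ and call $h(z)=\ell\cdot z$ the *height* of $z$. Let $\sigma=\max_eh(e)=h(e_*)$, and let $h_0$ be the smallest positive value of $h(e)$.

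A path of length $n\ge1$ is a *bridge* if $h(\gamma_0)\le h(\gamma_i)<h(\gamma_n)$ for all $i<n$. Its *slab* is $\{z:h(\gamma_0)\le h(z)<h(\gamma_n)\}$. Its height $h(\gamma_n-\gamma_0)$ is at least $h_0$, because the first step that changes the height goes up.

A time $0<k<n$ is a *cut time* if $h(\gamma_i)<h(\gamma_k)\le h(\gamma_j)$ whenever $i<k\le j$. A *piece* is a bridge without cut times. Every bridge is a concatenation of pieces in exactly one way, and every concatenation of pieces is a bridge. For a piece starting at $0$, put
$$f(\gamma)=\mathbb Ew(\gamma).$$

Concatenated bridges $\gamma^1,\dots,\gamma^k$ have disjoint slabs. Hence, if $g_i\ge0$ depends only on the weights in the slab of $\gamma^i$,
$$\mathbb E\prod_iw(\gamma^i)g_i=\prod_i\mathbb E[w(\gamma^i)g_i]. \tag{2.1}$$

Let $\Gamma_n$ be sets of bridges from $0$, possibly depending on the weights. We call $(\Gamma_n)$

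* *substantial* if $\mathbb P(w(\Gamma_n)\ge \mathrm e^{-\varepsilon n})\to1$ for every $\varepsilon>0$;
* *negligible* if $\mathbb Ew(\Gamma_n)\le C\mathrm e^{-cn}$.

By Markov's inequality, removing a negligible family from a substantial one leaves a substantial family. In particular, what remains is nonempty with probability tending to one.

### 2.2. Rare sites are rare along every path

**Lemma 3.** *Let $\mathcal B\subset\mathbb Z^d$ be a random set. Suppose that each event $\{z\in\mathcal B\}$ has probability at most $\pi$ and depends only on the weights within distance $r\ge1$ of $z$. For $n\ge3$, with probability at least $1-\mathrm e^{-\log^2n}$, every path from $0$ of length at most $n$ visits at most*
$$C_d\,r^d(\pi^{1/d}n+\log^2n)$$
*distinct sites of $\mathcal B$.*

*Proof.* Suppose that such a path visits $(4r+1)^dm$ sites of $\mathcal B$. Then $m\le n+1$, and we can select $m$ of these sites at mutual distances greater than $2r$. List them in order of first visit, and put $z_0=0$. Then $\sum_i|z_i-z_{i-1}|_1\le n$.

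There are at most $2^{dm}\binom{n+dm}{dm}\le(Cn/m)^{dm}$ such lists. Each lies in $\mathcal B$ with probability at most $\pi^m$. For $m=\lceil 3C\pi^{1/d}n+\log^2n\rceil$, the union bound is at most $\mathrm e^{-m}$. ∎

### 2.3. Tilting at a point of equality

Fix $x\ne0$ in the interior of $\mathbb D$ with $I_q(x)=I_a(x)$. Choose a subgradient $\theta$ of $I_a$ at $x$, and let $\theta_*$ be a minimizer in (1.1). Put
$$\lambda=\theta\cdot x-I_a(x),\qquad \ell=\theta-\theta_*,$$
$$w(z,e)=\omega(z,e)\mathrm e^{\theta\cdot e-\lambda},\qquad p(z,e)=\omega(z,e)\mathrm e^{\theta_*\cdot e-\lambda}.$$
Decrease $\kappa$ so that $w,p\ge\kappa$. Varadhan's lemma gives
$$\mathbb E\,w(\text{paths of length $n$ from }0)=\mathrm e^{o(n)}. \tag{2.2}$$
The quenched lower bound and the equality $I_q(x)=I_a(x)$ give, almost surely for each $\delta>0$,
$$\liminf_n\frac1n\log w\big(\gamma:\ \gamma_0=0,\ \text{length }n,\ |\gamma_n-nx|\le\delta n\big)\ge0. \tag{2.3}$$

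Since $\lambda\ge-I_a(0)$, formula (1.1) shows that $\sum_ep(z,e)\le1$. So $p$ defines a walk, killed at $z$ with probability $1-\sum_ep(z,e)$. Until the end of Section 4, $X$ denotes **this walk**. Its quenched and averaged laws are $P_z^\omega$ and $P_z$. Note that
$$w(\gamma)=p(\gamma)\,\mathrm e^{\ell\cdot(\gamma_n-\gamma_0)}.$$

Let $\tau_R$ be the first time that $|X_n|\ge R$. Hitting times are infinite if the walk is killed first. To reach distance $R$, the walk must survive its first departure from $R$ distinct sites. The environment at a new site is independent of the past, so
$$P_0(\tau_R<\infty)\le\Big(\mathbb E\sum_ep(0,e)\Big)^R. \tag{2.4}$$

**The case $\ell\cdot x\le0$.** By (2.3), $P_0(|X_n-nx|\le\delta n)\ge \mathrm e^{-C\delta n}$ for every $\delta>0$ and all large $n$. Since $x\neq0$, (2.4) forces $\sum_ep(0,e)=1$ a.s. Thus $\theta_*\in\Theta$ and $\lambda=\log\varphi_{\theta_*}$. The averaged rate function of $\omega^{\theta_*}$ at $x$ equals $I_a(x)-\theta_*\cdot x+\lambda=\ell\cdot x\le0$. Hence $x\in Z_{\theta_*}$, as Theorem 1 asserts.

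**Until the end of Section 4 we assume $h(x)=\ell\cdot x>0$.** Let $T_M$ be the first time that $h(X_n)\ge M$, and let $T_M^-$ be the first time that $h(X_n)<-M$.

**Lemma 4.** *We have $\sum_\gamma f(\gamma)\le1$. For $M>0$, $b\ge0$ and $R\ge1$,*
$$P_0(T_M<T_0^-)\le \mathrm e^{-M}, \tag{2.5}$$
$$P_0\Big(T_M<\infty,\ \max_{n\le T_M}|X_n|\le R,\ \min_{n\le T_M}h(X_n)\le-b\Big)\le(2R+1)^d\mathrm e^{-M-b}. \tag{2.6}$$

*Proof.* Suppose that the pieces of length at most $L$ have total $f$-mass $\rho>1$. Concatenations of $k$ of them have averaged weight $\rho^k$ and lengths in $[k,Lk]$. This contradicts (2.2).

Consider the bridges from $0$ that end on first reaching height at least $M$. Viewed as words in the pieces, they form a prefix-free set. Their averaged weight is therefore at most $1$, which gives (2.5).

On the event in (2.6), let $z$ be a lowest site visited before $T_M$. After its first visit to $z$, the walk reaches height $M$ without going below $h(z)$. Apply the quenched Markov property at this visit, bound the probability of the visit by $1$, and use (2.5). Summing over $z$ gives (2.6). ∎

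**Lemma 5.** *There is $C_0$ with the following property. For each $\varepsilon>0$ and all large $M$, there is a deterministic set $\Pi_M$ of bridges from $0$, with a common length at most $C_0M$ and a common endpoint $z_M$, such that $h(z_M)\ge M$ and*
$$\mathbb P\big(w(\Pi_M)\ge \mathrm e^{-\varepsilon M}\big)\to1\qquad(M\to\infty).$$
*Consequently the following family is substantial:*
$$\Gamma_n=\{\text{bridges from $0$ of length at most $n$ and height at least }n/C_0\}. \tag{2.7}$$

*Proof.* Fix a small $\delta>0$. For large $N$, take $z\in\mathbb Z^d$ with $|z-Nx|\le1$. Take an integer $N'=(1+2d\delta)N+O(1)$ with the parity of $|z|_1$. Let $W$ be the weight of the paths of length $N'$ from $0$ to $z$.

Each path of length $N$ counted in (2.3) can be extended to such a path. So $\log W\ge-C\delta N$ with probability tending to one. Also $|\log W|\le CN$ always. We may therefore fix $N$ with $\mathbb E\log W\ge-C\delta N$, where $C$ does not depend on $\delta$.

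Let $k=\lceil M/h(z)\rceil$. Let $\Pi_M$ consist of the paths that take $N'+1$ steps $e_*$, then $k$ translates of paths counted by $W$, and then $N'+1$ further steps $e_*$. These are bridges, of length at most $5M/h(x)$ for large $M$. Up to a bounded term, $\log w(\Pi_M)$ is a sum of $k$ finitely dependent copies of $\log W$. The law of large numbers finishes the proof if $\delta$ is small enough. ∎

## 3. Distant returns are exponentially unlikely

**Proposition 6.** *We have*
$$P_0\big(h(X_n)\ge0\text{ for some finite }n\ge\tau_R\big)\le C\mathrm e^{-cR}. \tag{3.1}$$

Combining this with (2.6), for $R$ a large multiple of $M$, gives
$$P_0(T_M<\infty)\le CM^d\mathrm e^{-M},\qquad M\ge1. \tag{3.2}$$

*Proof.* If killing has positive probability, (3.1) follows from (2.4). So assume that $p$ is an ordinary uniformly elliptic environment. We will show that
$$P_0\big(\min(T_{L/2},\tau_{L^2})\le T_L^-\big)\quad\text{is rapidly decreasing in }L. \tag{3.3}$$

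This suffices, by the following known results. Use orthonormal coordinates with first axis in the direction $-\ell$. The condition $(\mathcal P)_M$ of [BDR] requires the following for some sufficiently large $N$: started anywhere in $[N/3,N)\times(-N^3,N^3)^{d-1}$, the walk leaves $(-N/2,N)\times(-25N^3,25N^3)^{d-1}$ through the front face with averaged probability greater than $1-N^{-M}$. Thus (3.3) implies $(\mathcal P)_M$ for every $M$.

For $M>15d+5$, this implies condition (T′) by [BDR], and hence condition (T) by [GR], both in the direction $-\ell$. By [S, Theorem 1.1], under (T) the first regeneration time in this direction is finite, and the maximal displacement up to it has an exponential moment. After that time $h(X_n)<0$ forever. This gives (3.1).

**Step 1: for every $\eta>0$, $P_0(T_{\eta M}<T_M^-)\to0$.**

Apply Lemma 5 with $\varepsilon=\eta/2$, and put $H=h(z_M)$. The Markov property and (2.5) at height $H+\eta M$ give
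$$\mathbb E\Big[w(\Pi_M)\,P^\omega_{z_M}(T_{H+\eta M}<T_0^-)\Big]\le \mathrm e^{-\eta M}.$$
By translation invariance, $P_0(T_{\eta M}<T_H^-)\le \mathrm e^{-\eta M/2}+o(1)$. Now use $H\ge M$.

**Step 2: for every $\varepsilon>0$ there are $C_\varepsilon,c_\varepsilon>0$ such that, for large $M$,**
$$\mathbb P\Big(P_0^\omega(T_M^-<\tau_{C_\varepsilon M})<\mathrm e^{-\varepsilon M}\Big)\le \mathrm e^{-c_\varepsilon M}. \tag{3.4}$$

Let $B_{m,r}(z)$ be the quenched probability that the walk from $z$ goes below $h(z)-m$ before it goes above $h(z)$ or reaches distance $r$ from $z$. For large $r$, including $r=\infty$, this is at least $\kappa^{m/\sigma+1}$.

Force $\lceil\eta m/\sigma\rceil$ steps $-e_*$ and apply Step 1 at the site reached. Since the walk leaves every slab almost surely, $B_{m,\infty}(0)\ge\frac12\kappa^{\eta m/\sigma+1}$ with probability tending to one. As $\eta$ is arbitrary, $\mathbb E\log B_{m,\infty}(0)=o(m)$. Fix $m>\sigma$, and then a large finite $r$, such that
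$$\mathbb E\log B_{m,r}(0)\ge-\varepsilon m/4.$$

Put $t_0=0$ and $t_j=T^-_{jm}$ for $j\ge1$. Let $q_k$ be the quenched probability that, for each $j<k$, the walk during $[t_j,t_{j+1}]$ neither goes above $h(X_{t_j})$ nor reaches distance $r$ from $X_{t_j}$. Let $\nu_k$ be the law of $X_{t_k}$ conditioned on this event. Then
$$1\ge q_{k+1}/q_k\ge\sum_z\nu_k(z)B_{m,r}(z).$$

For $k\ge1$, the quantities $q_1,\dots,q_k,\nu_k$ depend only on the environment in $\{h\ge-km\}$. The relevant $B_{m,r}(z)$ are independent of that part of the environment. By Jensen's inequality, the bounded increments of $\log q_k$ have conditional means at least $-\varepsilon m/4$. Azuma's inequality gives $\mathbb P(\log q_k<-\varepsilon km/2)\le \mathrm e^{-ck}$. Taking $k=\lceil M/m\rceil$ proves (3.4).

**Step 3: $P_0(\tau_{2R}\le T_1^-)$ is rapidly decreasing.**

Fix $a>0$. Put $M=a\log R$, $\varepsilon=1/(2a)$ and $r=\lceil C_\varepsilon M\rceil$. A *trial* from $z$ runs until the walk reaches distance $r$ from $z$, which is a failure, or goes below $h(z)-M$ before that, which is a success. Call $z$ *good* if its quenched success probability is at least $\mathrm e^{-\varepsilon M}=R^{-1/2}$.

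By (3.4) and Lemma 3, outside an event of rapidly decreasing probability, every self-avoiding path of length $R$ from $0$ contains at least $R/2$ good sites. The range of the walk up to $\tau_R$ contains such a path.

Start a trial whenever the walk is at a good site and no trial is running. A trial visits at most $(2r+1)^d$ sites, so at least $k=R/(2(2r+1)^d)$ trials start by time $\tau_R$. The first $\lceil k\rceil$ trials all fail with probability at most $\exp(-kR^{-1/2})$, which is rapidly decreasing.

If one of them succeeds and $T_{M/2}>\tau_R$, then $T_1^-<\tau_{2R}$ for large $R$. Finally, $P_0(T_{M/2}\le\tau_R)\le CR^{d-a/2}$ by (2.6). Since $a$ is arbitrary, the claim follows.

**Step 4: proof of (3.3).**

Consider $L$ successive descents of the walk, each ending when the height has dropped by more than $1$. If each ends before reaching distance $L$ from its starting point, then $T_L^-<\tau_{L^2}$. Otherwise, the first descent that fails starts in $[-L^2,L^2]^d$. The quenched Markov property and a union bound give
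$$P_0(\tau_{L^2}\le T_L^-)\le L(2L^2+1)^dP_0(\tau_L\le T_1^-),$$
which is rapidly decreasing. Also $P_0(T_{L/2}\le\tau_{L^2})\le CL^{2d}\mathrm e^{-L/2}$ by (2.6). This proves (3.3). ∎

## 4. Equality forces a renewal structure

Let $W_R(z,y)$ be the weight of the pieces from $z$ to $y$ with radius exactly $R$. It depends only on sites that are within distance $R$ of $z$ and have height in $[h(z),h(y))$. We first show that long pieces have small weight in a typical environment.

**Lemma 7.** *There is $b>0$ such that $\sup_y\mathbb P(W_R(0,y)>\mathrm e^{-bR})$ is rapidly decreasing in $R$.*

*Proof.* Put $H=h(y)$. By (3.1), $\mathbb EW_R(0,y)\le C\mathrm e^{H-cR}$. Markov's inequality settles the case $H\le cR/2$. We may therefore assume that $cR/2\le H\le|\ell|_1R$.

Let $K\ge3\sigma$ be a large integer, to be fixed below. Put $n=\lceil H/K\rceil$, so that $n$ is of order $R$. Extend each piece from $0$ to $y$ by steps $e_*$ until it reaches height $nK$. This shows that, for large $R$,
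$$W_R(0,y)\le C_K\,\mathrm e^{nK}P_0^\omega(F), \tag{4.1}$$
where $F$ is the following event: $T_{nK}<\infty$, the trajectory up to $T_{nK}$ has radius at most $n^2$, and none of the times $T_{jK}$, $1\le j\le n-2$, is a cut time of this trajectory.

**Segments and defects.** An *entry site* is a site $z$ with $h(z)\in[jK,jK+\sigma)$ for some integer $j\ge0$. The *segment* from $z$ is the walk from $z$ up to $T_{(j+1)K}$, when this time is finite. Its *defect* $D$ is $0$ if its radius is at most $AK$ and it stays above $h(z)-K/2$. Otherwise $D=\lceil\text{radius}/K\rceil$. Let $u_k(z)$ be the quenched probability that the segment from $z$ exists and has defect $k$.

We can choose an integer $A$ and a number $\beta\in(0,1]$, both independent of $K$, such that
$$\mathbb Eu_k(z)\le CK^d\mathrm e^{-K-2\beta kK},\qquad k\ge0, \tag{4.2}$$
with $C$ also independent of $K$. Indeed:

* For $k>A$, (3.1) gives the bound $C\mathrm e^{-c(k-1)K}$. This is at most $C\mathrm e^{-K-ckK/2}$ if $A$ is large.
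* For $1\le k\le A$, the segment backtracks by at least $K/2$. So (2.6) gives $CK^d\mathrm e^{-3K/2}$.
* For $k=0$, (2.6) gives $CK^d\mathrm e^{-K}$.

On $F$, let $Y_j=X_{T_{jK}}$, let $D_j$ be the defect of the segment from $Y_j$, and let $s=\sum_{j<n}D_j$. Set
$$c_1=\frac1{4(|\ell|_1+2)},\qquad \varepsilon=\frac{\beta}{4(1+1/c_1)}.$$

**Large total defect.** Call an entry site $z$ *$k$-bad* if $u_k(z)>\mathrm e^{-K+\varepsilon K-\beta kK}$. This event depends only on sites within distance $r_k=(A+k)K$ of $z$. By (4.2), its probability is at most $\pi_k=CK^d\mathrm e^{-\varepsilon K-\beta kK}$.

Outside an event of rapidly decreasing probability, both of the following hold:

* no site of $[-n^2,n^2]^d$ is $k$-bad for any $k>\log^2n$;
* the conclusion of Lemma 3 holds for the $k$-bad sites, for all $k\le\log^2n$ and all path lengths $L\ge n$.

Fix such an environment. On $F$, the sites $Y_j$ are distinct and lie on a path from $0$ of length at most $L=dK(An+s)$. Let $J=\{j:Y_j\text{ is $D_j$-bad}\}$. Then
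$$\sum_{j\in J}(1+D_j)\le C\sum_{k\le\log^2n}(1+k)\,r_k^d\big(\pi_k^{1/d}L+\log^2L\big)\le\varepsilon(n+s). \tag{4.3}$$
The last inequality holds for large $K$ and then large $n$, because $K\sum_k(1+k)r_k^d\pi_k^{1/d}\to0$ as $K\to\infty$.

Prescribe values of $(D_j)$ and $J$ that satisfy (4.3). By the strong Markov property, they occur with quenched probability at most
$$\prod_{j\notin J}\mathrm e^{-K+\varepsilon K-\beta D_jK}\le\exp\{-nK+2\varepsilon K(n+s)-\beta Ks\}.$$
If $s>c_1n$, this is at most $\mathrm e^{-nK-\beta Ks/2}$. For a given $s$ there are at most $4^{n+s}$ choices of $(D_j)$ and $J$. We can therefore fix $K$ so large that, for large $n$,
$$\mathrm e^{nK}P_0^\omega(F,\ s>c_1n)\le \mathrm e^{-n}. \tag{4.4}$$

**Small total defect.** Call $j\in\{1,\dots,n-2\}$ *nice* if $|Y_{j+1}-Y_j|\le AK$ and none of the segments $j+1,\dots,n-1$ goes below $h(Y_j)$.

A segment with $D_i=0$ prevents no index from being nice. A segment with $D_i\ge1$ can affect only indices with $0\le i-j<|\ell|_1D_i+1$, and there are at most $(|\ell|_1+2)D_i$ of these. So if $s\le c_1n$ and $n\ge8$, at least $n/2$ indices are nice.

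Any two sites $z,z'$ in a slab of width at least $2\sigma$ are joined within the slab by a path of length at most $C|z-z'|$. To see this, first adjust the coordinates other than that of $e_*$, inserting a step $\pm e_*$ before any step that would leave the slab. Then move parallel to $e_*$.

Consequently, if $|Y_{j+1}-Y_j|\le AK$, there is a possible segment from $Y_j$ to $Y_{j+1}$ that has length at most $CAK$ and never goes below $h(Y_j)$. Its quenched probability is at least $\delta=\kappa^{CAK}$.

Condition on $T_{nK}<\infty$ and on $Y_0,\dots,Y_n$. The segments are then independent. Reveal them from last to first. Whether $j$ is nice is known before segment $j$ is revealed. If it is nice, then with conditional probability at least $\delta$ segment $j$ does not go below $h(Y_j)$, and in that case $T_{jK}$ is a cut time. Hence
$$P_0^\omega(F,\ s\le c_1n)\le(1-\delta)^{n/2}P_0^\omega(T_{nK}<\infty). \tag{4.5}$$

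By (3.2), $\mathrm e^{nK}$ times the right side of (4.5) has exponentially small mean. Markov's inequality, together with (4.1) and (4.4), proves the lemma. ∎

Lemma 7 does not bound $\mathbb EW_R$, since rare environments might dominate this mean. The equality of the rate functions rules that out.

**Proposition 8.** *The function $f$ is a probability distribution on pieces, and $\operatorname{rad}\gamma$ has all moments under $f$. For some $c_2>0$, the bridges from $0$ with between $c_2n$ and $n$ pieces form a substantial family.*

*Proof.* Call a piece from $z$ to $y$ of radius $R$ *heavy* if $W_R(z,y)>\mathrm e^{-bR}$, and *light* otherwise. This property depends only on the piece and on the weights in its slab, so (2.1) applies. The light pieces from $0$ of radius $R$ have weight at most $(2R+1)^d\mathrm e^{-bR}$.

Let $\pi_R$ be the probability that some heavy piece of radius $R$ starts at $0$. By Lemma 7, $\pi_R$ is rapidly decreasing. So is $\delta_R=C_dR^d\pi_R^{1/d}$. By a union bound and Lemma 3, the following holds with probability tending to one:

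> $(*)$ Every bridge from $0$ of length at most $n$ has no heavy piece of radius greater than $n^{1/(2d+4)}$. For each $R\le n^{1/(2d+4)}$, it has at most $\delta_Rn+C_dR^d\log^2n$ heavy pieces of radius $R$.

Let $\eta=1/(4C_0|\ell|_1)$. Choose $R_0$ so large that
$$\sum_{R\ge R_0}R\delta_R\le\eta/2,\qquad \sum_{R\ge R_0}(2R+1)^d\mathrm e^{-bR/2}\le b\eta/4.$$
Call a piece *long* if its radius is at least $R_0$. Under $(*)$ and for large $n$, the radii of the long heavy pieces of any bridge in the family $\Gamma_n$ of (2.7) sum to at most $\eta n$.

Now multiply the weight of each long light piece of radius $R$ by $\mathrm e^{bR/2}$. The total averaged weight of the pieces becomes at most $\mathrm e^{b\eta/4}$. By (2.1), the bridges in $\Gamma_n$ whose long light pieces have total radius above $\eta n$ have averaged weight at most $n\mathrm e^{-b\eta n/4}$. Remove this negligible family.

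Under $(*)$, the long pieces of each remaining bridge contribute at most $2\eta|\ell|_1n=n/(2C_0)$ to its height. Such a bridge therefore has at least $c_2n$ pieces, where $c_2=1/(2C_0|\ell|_1R_0)$. So the family $\Gamma_n'$ of bridges in $\Gamma_n$ with at least $c_2n$ pieces is substantial. If $\sum f<1$, it would also be negligible. Hence $\sum f=1$.

Finally, fix $R$. Let $g_R$ be the averaged weight of the heavy pieces from $0$ of radius $R$, and suppose $g_R>0$. By (2.1) and the binomial tail bound, the bridges in $\Gamma_n'$ with fewer than $g_Rc_2n/2$ such pieces form a negligible family. So, with probability tending to one, some bridge in $\Gamma_n'$ has at least that many. Comparing with $(*)$ gives $g_R\le2\delta_R/c_2$. Thus
$$f(\operatorname{rad}=R)\le(2R+1)^d\mathrm e^{-bR}+2\delta_R/c_2,$$
which is rapidly decreasing. ∎

## 5. Local biases are impossible in dimensions two and three

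In this section $d\in\{2,3\}$, and $w,\ell$ are arbitrary as in Section 2.1. We assume only that $f$ is a probability distribution under which the radius has all moments.

### 5.1. The size-biased measure

Define a measure $Q$ on paths and weights as follows. Concatenate i.i.d. pieces $(\gamma^i)_{i\in\mathbb Z}$ of law $f$. Let $S_i$ be the starting point of $\gamma^i$, with $S_0=0$. Call the slab of $\gamma^i$ *slab $i$*. Given the path, let the vectors $w(z,\cdot)$ be independent, with the law at $z$ tilted by $\prod_ew(z,e)^{n(z,e)}$. Here $n(z,e)$ counts the jumps of the path from $z$ to $z+e$.

If $\gamma$ is a bridge from $0$ with $k$ pieces, and $g\ge0$ depends only on the weights in its slab, then
$$E_Q[g;\ \gamma^0\cdots\gamma^{k-1}=\gamma]=\mathbb E[w(\gamma)g]. \tag{5.1}$$

Let $\xi$ be a bounded function of the weights within distance $r$ of $0$, with $\mathbb E\xi=0$. Let $\xi_y$ be its translate by $y$. Set
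$$a_y=E_Q[\xi_y\mid\text{path}],\qquad \mu_i=\sum_{y\in\text{slab }i}a_y,\qquad \bar\mu_i=\sum_{y\in\text{slab }i}|a_y|.$$

We have $a_y=0$ unless the path comes within distance $r$ of $y$. Every slab has width at least $h_0$. So there is a fixed $r'$ such that $\mu_i$ and $\bar\mu_i$ depend only on the pieces with indices in $[i-r',i+r']$. Moreover, every $y$ in slab $i$ with $a_y\ne0$ satisfies
$$|y-S_i|\le\rho_i:=r+2\sum_{|j-i|\le r'}\operatorname{rad}\gamma^j.$$
Thus $(\mu_i,\bar\mu_i,\rho_i)$ is a stationary, finitely dependent sequence with all moments. We call
$$m=E_Q\mu_0$$
the *bias* of $\xi$.

Let $v=E_QS_1$. Introduce the coordinates $t(z)=h(z)/h(v)$ and $z^\perp=z-t(z)v$. For $u\in\mathbb Z^d$ and an integer $N$, put
$$\Sigma_u=\{y:\ N/5\le t(y-u)\le4N/5\}.$$

### 5.2. A nonzero bias can be detected without seeing the path

**Lemma 9.** *Suppose $m\ne0$. For large $N$ there is an event $\mathcal A_0$, depending only on the weights in $\Sigma_0$, such that $\mathbb P(\mathcal A_0)\le C/\log N$ and its translates satisfy $Q(\mathcal A_u)\ge3/4$ for all $|u|\le\sqrt N$.*

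*Proof.* For a large constant $A$, define
$$B=\{y:\ N/4\le t(y)\le N/2,\ |y^\perp|\le A\sqrt N\},$$
$$V(z)=\frac1{t(z)}\,\mathbf 1\Big\{\sqrt N\le t(z)\le N/4,\ |z^\perp|\le A\sqrt{t(z)}\Big\},$$
$$U_u=\sum_{y\in u+B}\sum_zV(z-y)\,\xi_y\xi_z,\qquad \mathcal A_u=\Big\{U_u\ge\frac{m^2}{16}N\log N\Big\}.$$
For large $N$, $U_u$ depends only on the weights in $\Sigma_u$. Below, $C$ is independent of $A$, while $C_A$ may depend on it. Because $d\le3$,
$$\#B\le C_AN^2,\qquad \|V\|_2^2\le C_A\sum_{k\le N}\frac{k^{(d-1)/2}}{k^2}\le C_A\log N. \tag{5.2}$$
This is the only use of the assumption $d\le3$.

**Fluctuations.** Consider any product measure on the weights, and let $\zeta_y$ be $\xi_y$ minus its mean. Suppose that $V(z-y)V(z'-y')\ne0$ and $N$ is large. Then $E[\zeta_y\zeta_z\zeta_{y'}\zeta_{z'}]=0$ unless $|y-y'|\le2r$ and $|z-z'|\le2r$. Indeed, each of the four sites must be within $2r$ of another, while $z$ is much higher than $y$ and $z'$ is much higher than $y'$. Hence
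$$E\Big(\sum_{y\in u+B}\sum_zV(z-y)\zeta_y\zeta_z\Big)^2\le C\,\#B\,\|V\|_2^2\le C_AN^2\log N. \tag{5.3}$$
Applied to $\mathbb P$, this gives $\mathbb P(\mathcal A_0)\le C_A/\log N$.

Now let $|u|\le\sqrt N$; all estimates below are uniform in such $u$. The set $\Sigma_u$ is contained in the slabs $0\le i\le CN$. Under $Q$, given the path, the weights have a product law and $\xi_y=a_y+\zeta_y$. Put
$$\bar U_u=\sum_{y\in u+B}\sum_zV(z-y)a_ya_z.$$
The part of $U_u-\bar U_u$ that is quadratic in $\zeta$ is bounded by (5.3). By finite dependence and Young's convolution inequality, the linear part has conditional variance at most $C\|V\|_2^2(\sum_{0\le i\le CN}\bar\mu_i)^2$. Therefore
$$E_Q(U_u-\bar U_u)^2\le C_AN^2\log N. \tag{5.4}$$

**The conditional mean.** Let $\mathcal I=\{(i,k):N/4\le i\le N/2,\ \sqrt N\le k\le N/4\}$, and set
$$U^\circ=\sum_{(i,k)\in\mathcal I}\frac{\mu_i\mu_{i+k}}k.$$
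For fixed $k$, each product $\mu_i\mu_{i+k}$ has mean $m^2$ and is independent of all but a bounded number of the others. Their sum over $i$ thus has variance $O(N)$, uniformly in $k$. It follows that
$$\frac{U^\circ}{N\log N}\to\frac{m^2}8\quad\text{in }L^1(Q). \tag{5.5}$$

The difference $\bar U_u-U^\circ$ is the sum, over $0\le i,k\le CN$, over $y$ in slab $i$ and over $z$ in slab $i+k$, of
$$a_ya_z\Big[\mathbf 1\{y\in u+B\}V(z-y)-\frac{\mathbf 1\{(i,k)\in\mathcal I\}}k\Big]. \tag{5.6}$$
Here the second term is read as $0$ when $k=0$. Since $t(z-y)\ge c(k-1)$, the bracket is always at most $C/(1+k)$ in absolute value.

For a small fixed $c>0$, let $G_{ik}$ be the event that
$$\rho_i,\rho_{i+k}\le N^{1/8},\qquad |S_i-iv|\le cA\sqrt N,\qquad |S_{i+k}-S_i-kv|\le cA\,(k\vee\sqrt N)^{1/2}.$$
Chebyshev's inequality gives $Q(G_{ik}^c)\le C/A^2+o(1)$. By Cauchy–Schwarz,
$$E_Q[\bar\mu_i\bar\mu_{i+k};\,G_{ik}^c]\le C/A+o(1).$$

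On $G_{ik}$, for large $A$ and $N$, all $y,z$ in (5.6) with $a_ya_z\ne0$ satisfy
$$|t(y-u)-i|,\ |(y-u)^\perp|\le\tfrac A2\sqrt N,\qquad |t(z-y)-k|,\ |(z-y)^\perp|\le\tfrac A2(k\vee\sqrt N)^{1/2}.$$
So on $G_{ik}$ the bracket is $o(1)/(1+k)$ uniformly, with two kinds of exceptional pairs $(i,k)$:

* $i$ is within $N^{2/3}$ of $N/4$ or of $N/2$;
* $k\in[\frac12\sqrt N,2\sqrt N]\cup[N/8,N/2]$.

The sum of $1/(1+k)$ over the exceptional pairs is $O(N)$. Altogether,
$$E_Q|\bar U_u-U^\circ|\le(C/A+o(1))N\log N. \tag{5.7}$$
Fix $A$ large. Then (5.4), (5.5) and (5.7) give $Q(\mathcal A_u)\ge3/4$ for large $N$. ∎

### 5.3. Coarse graining

**Proposition 10.** *Suppose that some $\xi$ has nonzero bias. Then, for every $c_2>0$, the family of bridges from $0$ with between $c_2n$ and $n$ pieces is not substantial.*

*Proof.* Fix a large $N$. Let $[z]$ denote $z$ rounded down, coordinatewise, to the lattice $\lfloor\sqrt N\rfloor\mathbb Z^d$. A *block* is a concatenation of $N$ pieces. For a block from $z$ to $z'$, define
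$$\Delta=\frac{[z']-[z]-[Nv]}{\lfloor\sqrt N\rfloor}\in\mathbb Z^d.$$
Call the block *marked* if $\Sigma_{[z]}$ lies in its slab and $\mathcal A_{[z]}$ occurs. This depends only on the block and on the weights in its slab.

The blocks from any site $z$ have total averaged weight $1$. By (5.1), Lemma 9 and the law of large numbers for $S_N$, the marked ones have averaged weight at least $1/2$. Also, the averaged mean of $1+|\Delta|$ is at most a constant $C_1$ independent of $N$ and $z$, because $S_N$ has variance $O(N)$.

Let $k=\lfloor c_2n/N\rfloor$. Call a bridge in the family *typical* if at least $k/4$ of its first $k$ blocks are marked and these $k$ blocks satisfy
$$\prod_{j=1}^k(1+|\Delta_j|)\le(2C_1)^k. \tag{5.8}$$
Apply (2.1) block by block, once with a factor $1/2$ for each marked block and once with the factors $1+|\Delta_j|$. This shows that the non-typical bridges have averaged weight at most
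$$n\big(2^{k/4}(3/4)^k+2^{-k}\big).$$
So they form a negligible family.

The number of sequences $(\Delta_j)$ satisfying (5.8) is at most
$$(2C_1)^{(d+1)k}\Big(\sum_{\Delta\in\mathbb Z^d}(1+|\Delta|)^{-d-1}\Big)^k=C_2^k,$$
where $C_2$ does not depend on $N$. Each sequence determines the rounded starting points $u_j$ of the blocks.

If a typical bridge exists, then for one of these sequences at least $k/4$ of the events $\mathcal A_{u_j}$ occur, on disjoint sets $\Sigma_{u_j}$. By independence, this has $\mathbb P$-probability at most
$$(2C_2)^k(C/\log N)^{k/4}.$$
For $N$ large enough, this tends to $0$ as $n\to\infty$. So, with probability tending to one, the family consists only of its negligible part. ∎

## 6. Proofs of the main results

### Proof of Theorem 1(a)

For $\theta\in\Theta$, the rate functions of $\omega^\theta$ are $I_q(x)-\theta\cdot x+\log\varphi_\theta$ and $I_a(x)-\theta\cdot x+\log\varphi_\theta$. Both vanish on $Z_\theta$, so $I_q=I_a$ there.

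Conversely, suppose that $I_q(x)=I_a(x)$, and use the notation of Section 2.3. The case $\ell\cdot x\le0$ was settled there, so assume $h(x)>0$. Let
$$\Phi=\sum_ew(0,e)=\mathrm e^{-\lambda}\varphi_\theta.$$
If $\Phi=1$ a.s., then $\theta\in\Theta$, and the definition of $\lambda$ gives $x\in Z_\theta$. We exclude the other two possibilities.

**Suppose that $\Phi\le1$ a.s. and $\mathbb E\Phi<1$.** Then $w$ itself defines a killed walk. The argument for (2.4) shows that the family (2.7) is negligible. This contradicts Lemma 5.

**Suppose that $\mathbb P(\Phi>1)>0$.** By Propositions 8 and 10, we reach a contradiction once we construct a function $\xi$ with nonzero bias.

Choose a deterministic positive vector $w^\circ$ such that
$$\rho=\sum_ew^\circ(e)>1,\qquad \mathbb P\big(w(0,e)\ge w^\circ(e)\text{ for all }e\big)>0.$$
Since $\sum_ep(0,e)\le1$ a.s., we have $\sum_ew^\circ(e)\mathrm e^{-h(e)}\le1$. By Jensen's inequality, the homogeneous walk with step law $w^\circ/\rho$ has mean height increment at least $\log\rho>0$.

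This homogeneous walk stays at nonnegative heights forever with positive probability. By the law of large numbers, there are $c,C>0$ such that the following event has probability at least $c$ for all large $L$: until it first reaches height at least $L$, the walk stays in
$$\Lambda_L=\{z:\ 0\le h(z)<L,\ |z|\le CL\}.$$
Let $\Pi$ be the set of these stopped trajectories. It is a prefix-free set of bridges. Each has at least $L/\sigma$ steps, and the slab of each contains $\Lambda_L$. In particular, $w^\circ(\Pi)\ge c\rho^{L/\sigma}$.

Define
$$F=\{w(z,e)\ge w^\circ(e)\text{ for all }z\in\Lambda_L\text{ and all }e\},\qquad q=\mathbb P(F)>0,\qquad \xi=\mathbf 1_F-q.$$
By (5.1),
$$Q(F)\ge\sum_{\gamma\in\Pi}\mathbb E[w(\gamma);F]\ge c\,q\,\rho^{L/\sigma}. \tag{6.1}$$

We always have $a_y\ge-q$, and $a_y=0$ unless the path meets $y+\Lambda_L$. Keeping the term $y=0$ of $\mu_0$ exactly and bounding the others from below gives
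$$m\ge Q(F)-q\sum_{j\in\mathbb Z}E_Q\,\#\{y\in\text{slab }0:\ y+\Lambda_L\text{ meets }\gamma^j\}.$$
By stationarity, the $j$th term equals $E_Q\#\{y\in\text{slab }(-j):y+\Lambda_L\text{ meets }\gamma^0\}$. The sum is therefore at most $\#\Lambda_L\cdot E_Q(2\operatorname{rad}\gamma^0+1)^d\le CL^d$. With (6.1),
$$m\ge q\big(c\rho^{L/\sigma}-CL^d\big)>0$$
for large $L$. This is the required contradiction. ∎

### Proof of Theorem 1(b)

Here $X$ is again the original walk. We use two known facts, which follow from [RS] and from [BMRS2, Lemma 3.5 and its proof]. First,
$$I_a(x)=\sum_i|x_i|\log\frac{|x_i|}{\alpha(s_ie_i)}.$$
Second, there are sites $x^{(n)}=\sum_in_is_ie_i$ with $n_i\ge0$, $\sum_in_i=n$ and $n_i=0$ whenever $x_i=0$, such that $x^{(n)}/n\to x$ and
$$\tfrac1n\log P_0^\omega(X_n=x^{(n)})\to-I_q(x)\quad\text{a.s.}$$

Take $\ell=(s_1,\dots,s_d)$ and
$$w(z,s_ie_i)=|x_i|\,\frac{\omega(z,s_ie_i)}{\alpha(s_ie_i)},\qquad w(z,-s_ie_i)=0.$$
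The pieces of positive weight are single steps, and $f(s_ie_i)=|x_i|$. So Section 5 applies. Let $\Phi=\sum_ew(0,e)$, which has mean $1$.

Suppose that $I_q(x)=I_a(x)$. By the two facts, the bridges with $n$ pieces form a substantial family. The function $\xi=\Phi-1$ has bias $\mathbb E[(\Phi-1)\Phi]=\operatorname{Var}\Phi$. Proposition 10 forces $\Phi=1$ a.s.

Conversely, suppose that $\Phi=1$ a.s. Then $w$ defines a directed walk whose steps are i.i.d. with mean $x$ under the averaged law. It therefore has velocity $x$ in almost every environment. Changing back to the weights $\omega$ gives, almost surely,
$$\liminf_n\tfrac1n\log P_0^\omega(|X_n/n-x|\le\delta)\ge-I_a(x)-C\delta.$$
Apply the quenched upper bound and let $\delta\to0$. This gives $I_q(x)\le I_a(x)$. ∎

### Proof of Corollary 2

(i) The hypothesis says that $\sum_ec_e\,\omega(0,e)$ is a.s. constant only when all the $c_e$ are equal. Hence $\Theta=\{0\}$, and the condition in Theorem 1(b) never holds.

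(ii) The set is closed by continuity. The function $\theta\mapsto\operatorname{Var}\varphi_\theta$ is real-analytic. It is not identically zero, because the functions $\theta\mapsto \mathrm e^{\theta\cdot e}$ are linearly independent. So its zero set $\Theta$ is Lebesgue-null.

The function $\theta\mapsto\operatorname{ess\,sup}\varphi_\theta$ is strictly convex, so $\theta_*$ is its only minimizer. For $\theta\in\Theta\setminus\{\theta_*\}$ there is therefore $c>0$ such that
$$\sum_e\omega^\theta(0,e)\,\mathrm e^{(\theta_*-\theta)\cdot e}=\varphi_{\theta_*}/\varphi_\theta\le1-c\quad\text{a.s.}$$
By Jensen's inequality, the local drift of $\omega^\theta$ in the direction $\theta-\theta_*$ is bounded below by a positive constant. That is, $\omega^\theta$ is non-nestling.

For a non-nestling walk, the convex conjugate of the averaged rate function is analytic near $0$ [PZ, Y1]. Hence the conjugate $I_a^*$ is analytic near $\theta$, and $Z_\theta=\{\nabla I_a^*(\theta)\}$. The union of these sets is the image of a null set under a locally Lipschitz map, so it is null.

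By Theorem 1, the only other possible points of equality lie in $\{0\}$, in $\partial\mathbb D$, or, if $\theta_*\in\Theta$, in $Z_{\theta_*}$. The last set is contained in a segment, so all three are null. ∎
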